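# The Hitchin metric near nodal spectral curves is asymptotically Ooguri–Vafa

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaiotto, Moore and Neitzke predicted that near the generic part of the discriminant, Hitchin's hyperkähler metric is modelled on the Ooguri–Vafa metric. We prove this in every rank and degree, near any irreducible nodal spectral curve. The error is exponentially small with all derivatives, uniformly across the singular fibres. We deduce the predicted instanton correction to the semiflat metric along an open set of rays. We also show that the Hitchin metric has unbounded curvature even when it is complete.

## 1. Introduction

Let $C$ be a compact Riemann surface of genus at least 2. Let $\mathcal M_d$ be the moduli space of stable Higgs bundles $(E,\varphi)$ of rank $n\ge2$ and degree $d$, with Hitchin's metric $g_{L^2}$ [H]. Write $\mathrm{Hit}:\mathcal M_d\to\mathcal B$ for the Hitchin map, $N=\dim\mathcal B$, and $\varpi:\Sigma_b\to C$ for the spectral curve, with tautological form $\lambda$. Let $g_t$ be the pullback of $g_{L^2}$ under $(E,\varphi)\mapsto(E,t\varphi)$.

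### 1.1 Previous results

Over smooth spectral curves, $g_t$ approaches the semiflat metric $g_t^{\rm sf}$. Mazzeo–Swoboda–Weiss–Witt [MSWW] proved polynomial convergence in rank two. Exponential convergence was proved by Dumas–Neitzke [DN] on the rank two Hitchin section, by Fredrickson [F] along generic rays, and by Mochizuki [M2] for all smooth spectral curves. See [M3] for the rate in rank two and [Sw] for curvature in this region.

The semiflat metric is singular along the discriminant. There the conjectured model is the Ooguri–Vafa metric [OV]; see [GMN], [Ne, §7] and [T, §1]. The closest known results are these.

- Gross–Wilson [GW] proved the analogous statement for collapsing elliptic K3 surfaces.
- Tulli [T] identified the Ooguri–Vafa space with a space of framed wild harmonic bundles on $\mathbb P^1$. Nackan [Na] identified its symplectic forms with regularized Atiyah–Bott forms.
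- Lu [Lu] studied four-dimensional examples within the Gaiotto–Moore–Neitzke construction. Fredrickson–Zimet [FZ] constructed higher-dimensional model geometries. The metric on the rank two base near the discriminant is studied in [X1].
- He–Horn–Li [HHL] proved, in rank two, exponential asymptotics for the *restriction* of $g_{L^2}$ to the closed strata of singular fibres. For curves with $k$ nodes, this locus has complex codimension $2k$.

To my knowledge, the Hitchin metric of a closed curve has not previously been determined on a neighbourhood of a singular fibre.

### 1.2 Results

Fix $b_0\in\mathcal B$ such that $\Sigma_{b_0}$ is irreducible, with $k\ge1$ nodes and no other singularities. The situation of [Ne, §7] is $k=1$. Take $d=0$ for now.

The following coordinates are recalled in §2.3. On a neighbourhood $U$ of $b_0$, let $z_1,\dots,z_N$ be the periods of $\lambda$ over a system of A-cycles whose first $k$ members are the vanishing cycles. The smooth curves lie over $U'=\{z_1\cdots z_k\ne0\}$. Let $\tau$ be their period matrix and $Y=\operatorname{Im}\tau$. The fibre over $z\in U'$ is $\mathbb C^N/2\pi\mathrm i(\mathbb Z^N+\tau\mathbb Z^N)$. Its coordinate $w$ vanishes on a Hitchin section. Put $u=\operatorname{Re}w$.

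With $K_0$ the modified Bessel function, define
$$\kappa(\theta,\zeta)=\frac1\pi\sum_{m\ge1}\frac{(-1)^m}{m}K_0(m|\zeta|)\sin m\theta,$$
$$Q_i(z,\theta)=\sum_jY_{ij}\theta_j+\mathbf 1_{i\le k}\,\kappa(\theta_i,2tz_i),\qquad V_{ij}=\frac{\partial Q_i}{\partial\theta_j}.$$
Define angles $\theta_1,\dots,\theta_N$ on $\mathrm{Hit}^{-1}(U')$ by the equation $u=Q(z,\theta)$, and set
$$g_t^{\rm OV}=4\sum_{i,j}V_{ij}\left(t^2\,dz_i\,d\bar z_j+\partial\theta_i\,\bar\partial\theta_j\right).\tag{1}$$
This is the higher-dimensional Ooguri–Vafa metric: the generalized Gibbons–Hawking metric with potential $V$, written by the Legendre transform of [HKLR]. Setting $\kappa=0$ gives $g_t^{\rm sf}$.

**Theorem 1.** If $U$ is small and $t$ is large, then $g_t^{\rm OV}$ extends to a smooth hyperkähler metric on $M=\mathrm{Hit}^{-1}(U)$. There is $\delta>0$ such that, for every $j\ge0$,
$$\sup_M\left|\nabla^j\left(g_t-g_t^{\rm OV}\right)\right|=O(e^{-\delta t}).$$
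Norms and derivatives are those of $g_t^{\rm OV}$. The same holds in every degree $d$, after identifying $\mathrm{Hit}^{-1}(U)\subset\mathcal M_d$ with $M$ by the fixed twist constructed in §4.

**Corollary 2 (instanton corrections).** Restricted to the Hitchin section over $U'$,
$$g_t=g_t^{\rm sf}+\frac{4t^2}{\pi}\sum_{i\le k}\sum_{m\ge1}(-1)^mK_0(2mt|z_i|)\,|dz_i|^2+O(e^{-\delta t}).$$
If $\ell=\min_{i\le k}|z_i|$ satisfies $0<2\ell<\delta$, then on the fibre over $z$,
$$\lim_{t\to\infty}t^{-1}\log\sup|g_t-g_t^{\rm sf}|=-2\ell .$$

The terms with $m=1$ are those predicted by Gaiotto–Moore–Neitzke, with BPS invariant 1 for each orientation of each vanishing cycle. So on these rays both the predicted exponent and the predicted coefficient are correct.

**Corollary 3 (unbounded curvature).** For $k=1$, the metric $g_t$ has a sectional curvature equal to $-\frac1\pi\log t+O(1)$ at a point over $b_0$. Consequently, for every $C$ and all coprime $n\ge2$ and $d$, the complete Hitchin metric has unbounded curvature. This also holds with fixed determinant.

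We do not treat reducible curves or worse singularities, and we do not optimize $\delta$.

### 1.3 Method

We use the central idea of Fredrickson's paper [F], which builds on [DN] and [MSWW]. One keeps the Higgs moduli space fixed and writes $g_t$ as an integral over $C$ involving the harmonic metric and a single complex variation of it. Outside small discs around the branch points, the harmonic metric can be replaced by an abelian one. The contribution of the discs is then disposed of without being evaluated.

Here we apply this idea to compare the Hitchin metric *with itself*, before and after twisting the spectral sheaf outside the discs. The disc contributions cancel identically, even when branch points collide inside them. Hence $g_t$ has a triholomorphic torus symmetry up to exponentially small error (§4). A maximum principle then identifies the moment map of this symmetry, and the moment map determines the metric (§§6–7). An a priori bound on harmonic metrics (§3) takes the place of local model solutions.

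## 2. Preliminaries

### 2.1 The metric

Fix a real 2-form $\beta$ on $C$ of integral 1. The harmonic metric $h_t$ of $(E,t\varphi)$ solves
$$F_{h_t}+t^2[\varphi,\varphi^{\dagger}]=-2\pi\mathrm i\,\tfrac dn\,\beta\cdot\mathrm{Id}\tag{2}$$
([H], [Si]). The metric $g_t$ does not depend on $\beta$.

Let $(\bar\partial_s,\varphi_s)$, for $s$ in a ball $\mathbb B$, be a holomorphic family of stable Higgs bundles. Normalize $\det h_t$ to be smooth in $s$ and independent of $t$. Then $h_t$ is smooth in $(t,s)$. For a holomorphic derivative $\partial_v$ on $\mathbb B$, put $(\dot\eta,\dot\varphi)=\partial_v(\bar\partial_s,\varphi_s)$. For any family of metrics $h$, set
$$e_t(h;v)=|\dot\eta-\bar\partial\nu|_h^2+t^2|\dot\varphi+[\nu,\varphi]|_h^2,\qquad \nu=h^{-1}\partial_vh .$$
Here $|\alpha|^2$ is the positive 2-form $\pm\mathrm i\operatorname{tr}(\alpha\wedge\alpha^\dagger)$. Then
$$g_t(v,v)=2\int_Ce_t(h_t;v).\tag{3}$$
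Indeed, applying $\partial_v$ to (2) gives the single complex gauge condition of [F, Proposition 2.1]. It says that $(\dot\eta-\bar\partial\nu,\ t\dot\varphi+t[\nu,\varphi])$ is orthogonal to the complex gauge orbit. The integrand $e_t$ is invariant under gauge transformations holomorphic in $s$. It may therefore be computed in any local holomorphic frame on $C\times\mathbb B$.

Write $I,J,K$ for the complex structures of $g_t$, and $\omega_t=g_t(I\cdot,\cdot)$. We choose $J,K$ so that $\omega_J+\mathrm i\omega_K=2t\Omega$, where
$$\Omega(v_1,v_2)=\int_C\operatorname{tr}(\dot\varphi_1\wedge\dot\eta_2-\dot\varphi_2\wedge\dot\eta_1).$$

### 2.2 Two theorems of Mochizuki

**(A) Asymptotic orthogonality** [M1, Corollary 2.6]. Consider a rank $n$ harmonic bundle on the unit disc with Higgs field $tf\,d\xi$, $t\ge1$. Suppose the eigenvalues of $f$ are bounded by $c^{-1}$ and are pairwise at least $c$ apart. Then on the disc of radius $1/2$, vectors in distinct eigenlines satisfy
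$$|h(e,e')|\le c_1e^{-c_2t}|e||e'|,$$
where $c_1,c_2>0$ depend only on $n$ and $c$. This applies to (2) after locally multiplying $h_t$ by a scalar function.

**(B) The regular locus** [M2, main theorem]. On each compact subset of $\mathcal M_0$ with smooth spectral curves, $g_t-g_t^{\rm sf}$ is exponentially small. We use this only along the fibres. There $g_t^{\rm sf}$ is twice the $L^2$ metric on harmonic $(0,1)$-forms of $\Sigma_b$. By the bilinear relations it equals $\sum Y^{ij}dw_i\,d\bar w_j$, where $(Y^{ij})=Y^{-1}$.

### 2.3 Spectral data

Let $D_1\Subset D_2\Subset D_3$ be unions of small concentric discs around the points of $C$ over which $\Sigma_{b_0}$ is not étale. Take $\beta$ supported outside $\overline{D_3}$. For $b$ in a small neighbourhood $U$ of $b_0$, the curve $\Sigma_b$ is integral. Its part over $C\setminus D_1$ is canonically identified with one fixed covering $\Sigma^\circ$.

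Choose loops $\gamma_1,\dots,\gamma_N$ in $\Sigma^\circ$ lying over $C\setminus\overline{D_3}$. For $i\le k$, the loop $\gamma_i$ encircles one preimage of node $i$ in the normalization of $\Sigma_{b_0}$. The remaining loops are A-cycles of that normalization. Put $z_j=\oint_{\gamma_j}\lambda$.

The variation of $\lambda$ identifies $T_b\mathcal B$ with $H^0(\Sigma_b,\omega_{\Sigma_b})$. A section with zero $\gamma_j$-periods has no residues and no A-periods, so it vanishes. Thus the $z_j$ are coordinates. We take $U$ to be a polydisc in them centred at $b_0$, and shrink it freely.

Node $i$ persists along a hypersurface. By Cauchy's theorem this hypersurface is $\{z_i=0\}$. The standard degeneration formula [Fay, Chapter III] gives
$$\tau_{ij}=\mathbf 1_{i=j\le k}\,\frac{\log z_i}{2\pi\mathrm i}+\tau^0_{ij},\tag{4}$$
with $\tau^0$ holomorphic near $\overline U$. The tensor $\partial\tau_{ij}/\partial z_l$ is totally symmetric, because $\tau$ is symmetric and is the Jacobian of the B-periods of $\lambda$.

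Let $a_j$ be a closed real 1-form supported near $\gamma_j$ such that $\int\alpha\wedge a_j=\oint_{\gamma_j}\alpha$ for closed $\alpha$. Let $\mathcal N_w$ be the trivial line bundle with holomorphic structure $\bar\partial+\sum w_ja_j^{0,1}$. Tensoring spectral sheaves with $\mathcal N_w$ defines a holomorphic action of $G=(\mathbb C/2\pi\mathrm i\mathbb Z)^N$ on $M$. Its generators satisfy
$$\Omega(v,\partial_{w_j})=\int_{\Sigma^\circ}\dot\lambda\wedge a_j=dz_j(v).\tag{5}$$
Let $T\subset G$ be the compact torus, with real generators $X_j=\partial/\partial\operatorname{Im}w_j$.

We use the following standard facts ([BNR], [OS]). The manifold $M$ is proper over $U$. Its fibre over $b$ consists of the rank one torsion-free sheaves of a fixed degree on $\Sigma_b$. Those that fail to be locally free exactly at a set $S$ of nodes correspond bijectively to the line bundles of a fixed degree on the partial normalization at $S$.

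The classes $a_j^{0,1}$ are Serre dual to the normalized differentials. It follows that:

**(S)** The sheaves with given $b$ and $S$ form one $G$-orbit. On it, the linear relations among the $\partial_{w_j}$ are generated by $\partial_{w_i}=0$ for $i\in S$.

In degree zero, let $o(b)=\varpi_*\varpi^*K_C^{(n-1)/2}$ be a Hitchin section. The map
$$p:U\times G\to M,\qquad p(z,w)=w\cdot o(z),$$
is a local biholomorphism onto the locus of line bundles. This defines the coordinates $w$.

The involution $\sigma(E,\varphi)=(E^*,\varphi^{\mathsf T})$ is a holomorphic isometry of $g_t$ with $\sigma^*\Omega=-\Omega$. It fixes $o$, because the relative dualizing sheaf of $\Sigma_b/C$ is $\varpi^*K_C^{n-1}$. Hence $\sigma(z,w)=(z,-w)$, the section $o$ is Lagrangian, and (5) gives $\Omega=\sum dz_j\wedge dw_j$.

### 2.4 Moderate and negligible families

Consider a family of smooth tensors on a fixed manifold, defined for large $t$, and measure it in fixed charts. We borrow two terms from Colombeau.

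- The family is *moderate* if on each compact set each derivative is $O(t^A)$ for some $A$.
- It is *negligible* if for each compact set there is $\delta>0$ such that each derivative is $O(e^{-\delta t})$.

Order zero is included, and $A$ may change from line to line. The product of a moderate family and a negligible one is negligible. The inequality $\|f\|_{H^j}^2\le\|f\|_{L^2}\|f\|_{H^{2j}}$, applied after a cutoff, gives:

**(I)** A moderate family that is locally exponentially small in $L^2$ is negligible.

## 3. Polynomial bounds

**Lemma 4.** For every stable Higgs bundle of rank $n$ and every $t\ge1$,
$$t^{-(n-1)}h_1\le h_t\le t^{n-1}h_1.$$

The proof differentiates Hitchin's equation along the ray. That variation is also used in [X2] to study monotonicity of the energy density.

*Proof.* Put $S=\frac t2h_t^{-1}\partial_th_t$, which is self-adjoint and trace-free. Write locally $t\varphi=\phi\,d\xi$. Up to a scalar term independent of $t$, equation (2) reads $\partial_{\bar\xi}(h^{-1}\partial_\xi h)=[\phi,\phi^\dagger]$. Applying $\frac t2\partial_t$ gives
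$$\nabla_{\bar\xi}\nabla_\xi S=[\phi,\ \phi^\dagger+[\phi^\dagger,S]].$$

Let $s_1\ge\dots\ge s_n$ be the eigenvalues of $S$, and put $f_l=s_1+\dots+s_l$. Where $s_l>s_{l+1}$, the projection $P$ onto the top $l$ eigenvectors is smooth, and $\partial_\xi f_l=\operatorname{tr}(P\nabla_\xi S)$. Differentiate again, using the derivative of $[P,S]=0$. In an orthonormal eigenbasis we obtain
$$\begin{aligned}\partial_{\bar\xi}\partial_\xi f_l=\sum_{a\le l<b}\Big[&(s_a-s_b)\big(|(\nabla_\xi P)_{ab}|^2+|(\nabla_\xi P)_{ba}|^2\big)\\&+(s_a-s_b+1)|\phi_{ab}|^2+(s_a-s_b-1)|\phi_{ba}|^2\Big].\end{aligned}\tag{6}$$
So $f_l$ is subharmonic wherever $s_l-s_{l+1}>1$.

Let $m_l=\max_Cf_l$, so that $m_0=m_n=0$. Suppose $2m_l-m_{l-1}-m_{l+1}>1$. At every maximum of $f_l$ we then have
$$s_l-s_{l+1}=2f_l-f_{l-1}-f_{l+1}>1.$$
By the strong maximum principle $f_l$ is constant, and so this gap exceeds 1 everywhere. Now (6) forces $\nabla P=0$ and $[\varphi,P]=0$, contradicting stability.

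Therefore the sequence $m_l-l(n-l)/2$ is convex. It vanishes at both ends, so it is nonpositive. Taking $l=1$ and $l=n-1$ gives $|s_a|\le(n-1)/2$ for all $a$. Integrating in $t$ proves the lemma. ∎

Stable Higgs bundles are simple. Hence, uniformly in compact families and in fixed $L^2$ norms,
$$\|H-c_H\mathrm{Id}\|\le \mathrm{const}\cdot\big(\|\bar\partial H\|+\|[\varphi,H]\|\big),\tag{7}$$
where $c_H$ is the mean of $\frac1n\operatorname{tr}H$.

**Lemma 5.** In a holomorphic family of stable Higgs bundles, $h_t^{\pm1}$ are moderate on $C\times\mathbb B$. The families $g_t^{\pm1}$ are moderate on $\mathcal M_d$.

*Proof.* Lemma 4 bounds $h^{\pm1}=h_t^{\pm1}$ polynomially. In a holomorphic frame put $\mathcal A=h^{-1}\partial_\xi h$. Equation (2) says $\partial_{\bar\xi}\mathcal A=\mathcal R$, where $\mathcal R$ is polynomial in $t$ and $h^{\pm1}$ with smooth coefficients. Integrate
$$\partial_{\bar\xi}\partial_\xi\operatorname{tr}h=\operatorname{tr}(\partial_{\bar\xi}h\,h^{-1}\partial_\xi h)+\operatorname{tr}(h\mathcal R)$$
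against a cutoff. This bounds $\mathcal A$ polynomially in $L^2_{\rm loc}$. Interior estimates for $\partial_{\bar\xi}\mathcal A=\mathcal R$, alternated with $\partial_\xi h=h\mathcal A$, then bound all derivatives along $C$ polynomially.

For parameter derivatives we use induction on the order. If $\partial^\alpha$ is a real derivative on $\mathbb B$, then $\nu=h^{-1}\partial^\alpha h$ is self-adjoint. Differentiating (2) expresses
$$\nabla_{\bar\xi}\nabla_\xi\nu-[\phi,[\phi^\dagger,\nu]]$$
through terms with fewer parameter derivatives of $h$. Differentiating $\log\det h$ does the same for $\operatorname{tr}\nu$.

Pair the displayed expression with $\nu$ and integrate. Then (7) and Lemma 4 give a polynomial $L^2$ bound for $\nu$. The operator has fixed principal part, and its other coefficients have polynomially bounded derivatives along $C$. Elliptic estimates complete the induction.

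By (3), $g_t$ is moderate. Its volume form is a constant times $t^{2N}\Omega^N\wedge\bar\Omega^N$, so $g_t^{-1}$ is moderate too. ∎

## 4. Twisting is an asymptotic isometry

A *twist of degree* $d'\in\mathbb Z$ is a Hermitian holomorphic line bundle $\mathcal N$ on $\Sigma^\circ$ with curvature $-2\pi\mathrm i\frac{d'}n\varpi^*\beta$, together with a holomorphic unit section over $D_3\setminus D_1$.

Given $(E,\varphi)$ lying over $U$, write $E=\varpi_*\mathcal L$ over $C\setminus D_1$. Replace it there by $\varpi_*(\mathcal L\otimes\mathcal N)$, and leave it unchanged over $D_3$. This defines a biholomorphism $\mathrm{Tw}_{\mathcal N}$ between the parts of $\mathcal M_d$ and $\mathcal M_{d+d'}$ over $U$.

Twists of every degree exist. Take a line bundle of degree $d'$ on the normalization of $\Sigma_{b_0}$ and give it the prescribed curvature. It is flat over $D_3$, whose preimage is a union of discs, so it has the required unit section. The bundles $\mathcal N_w$ with $w$ imaginary are twists of degree zero.

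**Proposition 6.** The family $\mathrm{Tw}_{\mathcal N}^*g_t-g_t$ is negligible. The estimates are uniform for $\mathcal N=\mathcal N_w$ with $w\in\mathrm i[0,2\pi]^N$.

*Proof.* Work with a local universal family $(E,\varphi)$ on $C\times\mathbb B$, and let $(E',\varphi')$ be its twist.

Over $C\setminus D_1$, let $h_t^{\rm diag}$ be the metric that agrees with $h_t$ on each eigenline and makes the eigenlines orthogonal. Let $\chi$ be a cutoff supported in $D_2$ and equal to 1 near $\overline{D_1}$. Put
$$\tilde h=\chi h_t+(1-\chi)h_t^{\rm diag}.$$
By (A), Lemma 5 and (I), $\tilde h-h_t$ is negligible.

Define a metric $\tilde h'$ on $E'$ to be $\tilde h$ over $D_3$. Outside $D_2$, define it by tensoring each eigenline metric with the metric of $\mathcal N$. The two definitions agree on the overlap. By the curvature condition, $\tilde h'$ solves (2) in degree $d+d'$ up to a negligible error. Moreover,
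$$e_t(\tilde h';v)=e_t(\tilde h;v)\quad\text{pointwise on }C.\tag{8}$$
Over $D_3$ this holds because all the data coincide. Outside $D_2$, use holomorphic eigenframes. Both metrics are diagonal, and their entries differ by factors independent of $s$. So $\nu$ and $\dot\varphi$ are the same diagonal matrices on both sides.

It remains to compare $\tilde h'$ with the harmonic metric $h'_t=\tilde h'H$. By Lemma 5, $H^{\pm1}$ are moderate. Subtracting the equations for the two metrics gives the Donaldson–Simpson identity (cf. [Si, Lemma 3.1])
$$\partial_{\bar\xi}\partial_\xi\operatorname{tr}H=|H^{-1/2}\nabla_\xi H|^2+|H^{-1/2}[\phi'^\dagger,H]|^2+\operatorname{tr}(H\mathcal E).$$
Here norms, adjoints and $\nabla$ are those of $\tilde h'$, and $\mathcal E$ is negligible.

Integrate over $C$ and take adjoints. This shows that $\bar\partial H$ and $[\varphi',H]$ are exponentially small in $L^2$. By (7) and (I), $H-c_H(s)\mathrm{Id}$ is negligible. The functions $c_H^{\pm1}$ are moderate, so $c_H^{-1}h'_t-\tilde h'$ is negligible.

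Multiplying a metric by a function of $s$ does not change $e_t$. The proposition now follows from (3) and (8). Every estimate used is uniform in compact smooth families of twists. ∎

This reduces Theorem 1 to degree zero, which we assume from now on. It also shows that if $\bar\omega_t$ is the $T$-average of $\omega_t$, then
$$\bar\omega_t-\omega_t\ \text{ is negligible.}\tag{9}$$

## 5. The model across the singular fibres

### 5.1 A toric chart

Put $x_j=e^{w_j}$ for all $j$, and $y_i=z_i/x_i$ for $i\le k$. Then $U\times G$ is the open subset $\{x_1\cdots x_k\ne0\}$ of
$$\tilde M=\left\{\big((x_i,y_i)_{i\le k},(z_j,x_j)_{j>k}\big)\in\mathbb C^{2k}\times(\mathbb C\times\mathbb C^*)^{N-k}:\ z\in U\right\},$$
where $z_i=x_iy_i$ for $i\le k$. The action of $G$ extends to $\tilde M$. The next lemma is a form of Mumford's toric description of degenerating Jacobians.

**Lemma 7.** After shrinking $U$, the map $p$ extends to a surjective equivariant local biholomorphism $\tilde M\to M$.

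*Proof.* Choose a sheaf $m_0$ over $b_0$ that is not locally free at any node. It is fixed by the subtorus $T^k$ of the first $k$ circles. By (S), the fixed locus of $T^k$ is the family of Picard varieties of the normalized curves over $\{z_1=\dots=z_k=0\}$. It has codimension $2k$.

The action is symplectic and effective. So the normal weights at $m_0$ are $\pm\chi_1,\dots,\pm\chi_k$, where the $\chi_i$ form a basis of the character lattice. Each circle $\bigcap_{j\ne i}\ker\chi_j$ is the stabilizer of a nearby point, so by (S) it is a coordinate circle. Linearizing the action therefore gives coordinates in which
$$\partial_{w_i}=x_i'\partial_{x_i'}-y_i'\partial_{y_i'}\qquad(i\le k).$$

The function $z_i$ is invariant and vanishes on $\{x_i'=y_i'=0\}$. Hence it is $x_i'y_i'$ times an invariant function. By (5), $dz_i$ vanishes only to first order at $m_0$, so that function is a unit. Absorb it into $y_i'$.

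By (5) and (S), the $z_j$ with $j>k$ can be taken among the invariant coordinates. Set the other invariant coordinates to zero, and flow this slice by the $\partial_{w_j}$ with $j>k$, which are transverse to it. We obtain a local biholomorphism
$$p':\{|x_i|,|y_i|<2\varepsilon\ (i\le k),\ \ |w_j|<\varepsilon\ (j>k)\}\to M$$
that preserves $z$ and intertwines all the $\partial_{w_j}$. Shrink $U$ so that $|z_i|<\varepsilon^2$ for $i\le k$. Then the $G$-translates of this domain cover $\tilde M$.

The section $\{x_i=\varepsilon\ (i\le k),\ w_j=0\ (j>k)\}$ is mapped by $p'$ to line bundles. After shrinking $U$ and translating by a holomorphic map $U\to G$, we may assume that $p'=p$ along a section. Equivariance and analytic continuation then give $p'=p$ wherever both are defined. The translates of $p'$ provide the extension. It is surjective because its image meets every orbit in (S). ∎

**Lemma 8.** Let $f_t$ be moderate on $M$. Suppose that over each closed concentric polydisc in $U$ there is $\eta>0$ such that $f_t=O(e^{-\eta t})$ on the set $\{\min_{i\le k}|z_i|\ge e^{-\eta t}\}$. Then $f_t$ is negligible.

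*Proof.* In a compact subset of $\tilde M$, every point is within distance $O(e^{-\eta t/2})$ of that set. Use the polynomial bound on first derivatives, and then (I). ∎

### 5.2 The potential

On $\mathbb R\times\mathbb C^*$ define the harmonic functions
$$\mathsf q(\theta,\zeta)=-\frac{\theta}{2\pi}\log|\zeta|+\kappa(\theta,\zeta),\qquad \mathsf v=\partial_\theta\mathsf q .$$
Poisson summation ([OV], [GW, §3]) gives
$$\mathsf v=\mathrm{const}+\frac12\sum_{l\text{ odd}}\left(\frac1{\sqrt{(\theta-l\pi)^2+|\zeta|^2}}-\frac1{|l|\pi}\right).$$
Thus $\mathsf q=\int_0^\theta\mathsf v$ is smooth and harmonic off the rays $\{\zeta=0,\ |\theta|\ge\pi\}$.

Let $\varrho$ be the distance to the set of poles $(l\pi,0)$, $l$ odd. The two expansions give
$$\mathsf v=\frac1{2\varrho}+O(\log(2+|\zeta|)),\qquad \mathsf q(\theta+2\pi,\zeta)=\mathsf q(\theta,\zeta)-\log|\zeta|.\tag{10}$$
For $|\theta|\le\pi$ and $j=1,2$, they also give
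$$\mathsf q=O(1+|\log\varrho|),\qquad |\nabla^j\mathsf q|+|\nabla^j\mathsf v|=O\big(\varrho^{-3}+\log(2+|\zeta|)\big).\tag{11}$$

Put $\Lambda=\frac1{2\pi}\log2t$ and $Y^0=\operatorname{Im}\tau^0$. By (4),
$$Q_i=\sum_jY^0_{ij}\theta_j+\mathbf 1_{i\le k}\big(\Lambda\theta_i+\mathsf q(\theta_i,2tz_i)\big).\tag{12}$$
In particular, **the entries of $Q$ and $V$ are harmonic in each variable $(\theta_i,2tz_i)\in\mathbb R^3$ separately.**

**Proposition 9.** For large $t$ we have $V\ge c>0$, uniformly. Formula (1) extends to a hyperkähler metric on $M$ with holomorphic symplectic form $2t\Omega$, and
$$\iota_{X_j}\omega_t^{\rm OV}=-d\theta_j.$$
The families $e^{\mathrm i\theta_j}$ and $(g_t^{\rm OV})^{\pm1}$ are moderate on $M$.

*Proof. Positivity.* For a real unit vector $a$, the function $a^{\mathsf T}Va$ is superharmonic in each $(\theta_i,2tz_i)$ and periodic in $\theta_i$. It is therefore bounded below by its values where all $|z_i|$, $i\le k$, equal the radius of $U$. There $V=Y+o(1)$, and $Y$ is uniformly positive.

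Consequently, for $z\in U'$, the map $Q(z,\cdot)$ is a diffeomorphism of $\mathbb R^N$, and
$$|Q(z,\theta)-Q(z,\theta')|\ge c|\theta-\theta'|.\tag{13}$$
The period translation $w\mapsto w-2\pi\mathrm i\tau e_j$ adds $2\pi e_j$ to $\theta$. So (1) is well defined over $U'$.

*The hyperkähler property.* Put
$$\alpha_i=2\sum_jV_{ij}\,\partial\theta_j=dw_i-2\sum_j\frac{\partial Q_i}{\partial z_j}dz_j .$$
Since $\partial Q_i/\partial z_j$ is symmetric,
$$g_t^{\rm OV}=\sum\big(4t^2V_{ij}dz_id\bar z_j+V^{ij}\alpha_i\bar\alpha_j\big),\qquad 2t\Omega=\sum2t\,dz_j\wedge\alpha_j .$$
At each point this is the standard quaternionic Hermitian structure. Its fundamental form is
$$\omega_t^{\rm OV}=2\mathrm it^2\sum V_{ij}\,dz_i\wedge d\bar z_j+\sum d\theta_j\wedge\operatorname{Im}\alpha_j ,$$
which gives the formula for $\iota_{X_j}\omega_t^{\rm OV}$. The derivatives of $V_{ij}$ in $z_l$, in $\bar z_l$ and in $\theta_l$ are each totally symmetric in $i,j,l$. Hence
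$$d\omega_t^{\rm OV}=2\mathrm i\sum\big(t^2\partial_{\theta_i}\partial_{\theta_j}Q_l+\partial_{z_i}\partial_{\bar z_j}Q_l\big)\,d\theta_l\wedge dz_i\wedge d\bar z_j,$$
which vanishes by (12). All three 2-forms are closed, so the metric is hyperkähler.

*Extension of $\theta$.* Every point over $U'$ has a lift with $\theta\in[-2\pi,0]^N$. For $i\le k$, the function $Q_i$ increases in $\theta_i$ from $\log|z_i|+O(1)$ at $-2\pi$ to $O(1)$ at $0$. For $j>k$, $Q_j$ is bounded. So over a compact subset of $U$, these lifts lie in a compact subset of $\tilde M$ independent of $t$. It suffices to work at these lifts and their limit points.

For $i\le k$ put
$$\hat\theta_i=\theta_i+\pi,\qquad r_i=\sqrt{\hat\theta_i^2+4t^2|z_i|^2},\qquad R_i=Q_i-\tfrac12\log(r_i+\hat\theta_i).$$
Put $R_j=Q_j$ for $j>k$. The identity
$$\mathsf q-\tfrac12\log(r+\hat\theta)=\int_0^\theta\Big(\mathsf v-\frac1{2r}\Big)d\theta-\tfrac12\log\Big(\pi+\sqrt{\pi^2+|\zeta|^2}\Big)$$
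shows that $R(z,\theta)$ is smooth for $\theta$ near $[-2\pi,0]^N$. It also shows that $R$ and $\partial_\theta R$ are $O(\log t)$, and that all derivatives of $R$ are polynomially bounded.

Set $\hat x_i=x_ie^{-R_i}$ and $\hat y_i=2ty_ie^{R_i}$. Over $U'$, the equation $u=Q$ is equivalent to the smooth system
$$\hat\theta_i-\tfrac12\big(|\hat x_i|^2-|\hat y_i|^2\big)=0\quad(i\le k),\qquad R_j-\log|x_j|=0\quad(j>k).$$
At a solution, $2r_i=|\hat x_i|^2+|\hat y_i|^2$. So the Jacobian of the system in $\theta$ is $\mathsf DV$, where $\mathsf D=\operatorname{diag}(2r_1,\dots,2r_k,1,\dots,1)$. Its inverse satisfies
$$V^{-1}\mathsf D^{-1}=1+V^{-1}(\mathsf D^{-1}-V)=O(\log t).$$
This bound persists at limit points. The implicit function theorem gives a smooth local solution there, which agrees with $\theta$ over $U'$ by (13). Implicit differentiation bounds all its derivatives polynomially.

*Extension of the metric.* The only terms of (1) that are not visibly smooth and moderate are $\frac1{2r_i}\big(|2t\,dz_i|^2+|2\partial\theta_i|^2\big)$. Drop the index $i$, regard $R$ as a function on $\tilde M$, and put
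$$\mathsf a=e^{-R}(dx-2x\,\partial R),\qquad\mathsf b=2te^{R}(dy+2y\,\partial R).$$
Then $2t\,dz=\hat y\,\mathsf a+\hat x\,\mathsf b$ and $2\partial\theta=\bar{\hat x}\,\mathsf a-\bar{\hat y}\,\mathsf b$. So the term equals $|\mathsf a|^2+|\mathsf b|^2$, which is smooth and moderate. By continuity, the volume form is still the one determined by $2t\Omega$. This gives nondegeneracy and moderateness of the inverse. ∎

## 6. The moment map of the averaged metric

**Lemma 10.** There is a moderate family of maps $\Theta:\tilde M\to\mathbb R^N$ with $d\Theta_j=-\iota_{X_j}\bar\omega_t$ and the following properties.

1. Over $U'$, the function $\Theta-Y^{-1}u$ descends to $M$. It is exponentially small over compact subsets of $U'$.
2. For $i\le k$, $\Theta_i=-\pi$ on $\{x_i=y_i=0\}$.
3. For $i\le k$, $|\Theta_i|<\pi$ on $(U\times G)\cap\{z_i=0\}$. Also $|\Theta_i|\le\pi$ on $\{y_i=0\}$, and $|\Theta_i+2\pi|\le\pi$ on $\{x_i=0\}$.

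*Proof.* On a smooth fibre, the cohomology class of $\omega_t$ is independent of $t$, by homotopy invariance. By (B), it is the class of
$$\omega^{\rm sf}=\sum Y^{ij}du_i\wedge d\operatorname{Im}w_j.$$
So on that fibre $\bar\omega_t-\omega^{\rm sf}$ has a $T$-invariant primitive. By Cartan's formula, $-\iota_{X_j}\bar\omega_t-d(Y^{-1}u)_j$ is exact on the fibre.

In particular, the closed form $\iota_{X_j}\bar\omega_t$ has zero periods on the $T$-orbits in that fibre. These orbits generate $H_1(\tilde M)$, so $\Theta$ exists. The same exactness shows that $\Theta-Y^{-1}u$ descends.

The involution $\sigma$ preserves $\bar\omega_t$ and reverses $X_j$. We can therefore normalize $\Theta$ so that $\Theta(z,-w)=-\Theta(z,w)$. Then $\Theta$ is moderate, by Lemma 5. On each smooth fibre, $\Theta-Y^{-1}u$ is odd, so it vanishes at $w=0$ and at all half-periods. Its derivative along the fibre is exponentially small by (B). This proves part 1.

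The function $\Theta_i$ is constant on the connected set $\{x_i=y_i=0\}$, where $X_i$ vanishes. At the half-period $w=\pi\mathrm i\tau e_i$ we have $\Theta=Y^{-1}u=-\pi e_i$. By (4), this half-period converges to a point with $x_i=y_i=0$ as $z_i\to0$. This proves part 2.

On $U\times G$ we have $\partial\Theta_i/\partial u_i>0$, since $\bar\omega_t$ is positive. If $z_i=0$, then $(x_i,y_i)\to(0,0)$ as $u_i\to-\infty$. Hence $\Theta_i>-\pi$ there, and oddness gives $\Theta_i<\pi$. The bound on $\{y_i=0\}$ follows by continuity.

Finally, the map $w\mapsto2\pi\mathrm i\tau e_i-w$ exchanges $x_i$ and $y_i$ up to units, and sends $\Theta_i$ to $-\Theta_i-2\pi$. This gives the bound on $\{x_i=0\}$. ∎

By part 1 and continuity, $\Theta$ modulo $2\pi$ descends to all of $M$.

## 7. Proof of Theorem 1

**Proposition 11.** The families $e^{\mathrm i(\Theta_j-\theta_j)}-1$ are negligible on $M$.

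*Proof.* Fix a closed concentric polydisc $U_1\subset U$ of radius $\rho$. Put $M_1=\mathrm{Hit}^{-1}(U_1)$, and choose a compact set $\tilde M_1\subset\tilde M$ with image $M_1$. Define
$$\mu_j=(\Theta_j,2tz_j)\in\mathbb R^3,\qquad\varrho_i=\varrho(\mu_i)\quad(i\le k).$$
The $\varrho_i$ are continuous functions on $M$. By Lemma 10(2) and moderateness,
$$\varrho_i\le t^A(|x_i|+|y_i|)\quad\text{on }\tilde M_1.\tag{14}$$

By Lemma 10(3), $\mu_i$ avoids the singular rays of $\mathsf q$ on $U\times G$. Hence
$$f=u-Q(z,\Theta)$$
is smooth there. It is invariant under period translations, so it descends to the locus of line bundles in $M$. We will estimate $f$ by the maximum principle.

**Step 1: an operator.** Fix $i\le k$ and a line bundle in $M_1$. By (5) and (9), the $g_t$-gradients of the components of $\mu_j$ are
$$\nabla\Theta_j=-IX_j+\text{negligible},\qquad\nabla(2t\operatorname{Re}z_j)=-KX_j,\qquad\nabla(2t\operatorname{Im}z_j)=JX_j.\tag{15}$$
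The $X_j$ form a complex basis of a Lagrangian subspace, and hence a quaternionic basis of the tangent space. Let $\mathcal H$ be the quaternionic line orthogonal to all $X_j$ with $j\ne i$. Let $X$ be the projection of $X_i$ to $\mathcal H$. Let $\Delta_{\mathcal H}$ be the trace over $\mathcal H$ of the $g_t$-Hessian.

Since $\mathcal H$ is $I$-invariant, $\Delta_{\mathcal H}$ kills the pluriharmonic functions $u_j$, $\operatorname{Re}z_j$ and $\operatorname{Im}z_j$. By (15), $d\Theta_j\circ J$ differs from a closed form by a negligible one. Thus
$$\nabla^2\Theta_j(v,v)+\nabla^2\Theta_j(Jv,Jv)=-d(d\Theta_j\circ J)(v,Jv)$$
is exponentially small for unit vectors $v$. So is $\Delta_{\mathcal H}\Theta_j$.

Let $\Delta_i$ be the Euclidean Laplacian in the $i$-th factor of $(\mathbb R^3)^N$. For any function $\Phi$ smooth near the value of $\mu=(\mu_1,\dots,\mu_N)$, the chain rule and (15) give
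$$\Delta_{\mathcal H}(\Phi\circ\mu)=|X|^2\,\Delta_i\Phi+O(e^{-\delta t})\big(|\nabla\Phi|+|\nabla^2\Phi|\big).\tag{16}$$
Here $\delta>0$ and the implied constant are uniform on $M_1$.

By Lemma 10(1) and the decay of $K_0$, we may decrease $\delta$ so that
$$f=O(e^{-\delta t})\quad\text{on }Z=M_1\cap\{|z_1|=\dots=|z_k|=\rho\}.\tag{17}$$
Put $\epsilon=e^{-\delta t/6}$ and
$$W=\{m\in M_1:\ \varrho_i(m)\ge\epsilon\text{ for all }i\le k\}.$$
This compact set contains $Z$. By (14) it consists of line bundles.

By Lemma 10(3), each point of $W$ has a lift to $U\times G$ with $\Theta\in[-\pi,\pi]^N$. Indeed, the $j$-th period translation is available unless $j\le k$ and $z_j=0$, and in that case it is not needed. Apply (16) at this lift, using (11) and the separate harmonicity of $Q$ and $V$. On $W$ we obtain
$$\Delta_{\mathcal H}f_l=O(\epsilon^3),\qquad\Delta_{\mathcal H}\big(V_{jj}(z,\Theta)\big)=O(\epsilon^3).\tag{18}$$

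The vectors $JX_j$ and $KX_j$ are orthogonal to the fibre. So $|X|$ is the distance from $X_i$ to the complex span of the other $X_j$. In the Euclidean coordinates of $\tilde M$, that distance is $(|x_i|^2+|y_i|^2)^{1/2}$. Lemma 5 and (14) therefore give, on $W$,
$$\Delta_{\mathcal H}\sum_{j\le k}|z_j|^2=t^{-2}|X|^2\ge t^{-A}\epsilon^2.\tag{19}$$

**Step 2: the rough bound $|f|\le t^A$ on $W$.** By continuity it suffices to consider points of $\tilde M_1$ over $U'$ with all $\varrho_i\ge\epsilon/2$. There $\Theta=O(t^A)$, so the bound is clear for $f_j$ with $j>k$. For $i\le k$, (10) and (12) give
$$\begin{aligned}f_i&=\log|x_i|-\mathsf q(\Theta_i,2tz_i)+O(t^A)\\&=-\log|y_i|-\mathsf q(\Theta_i+2\pi,2tz_i)+O(t^A).\end{aligned}$$
Suppose $|x_i|\ge|y_i|$, and use the first line. By (14), $\log|x_i|=O(t)$. There are two cases.

- If $|y_i|\ge\epsilon^2$, then $\log|2tz_i|=O(t)$. So $\mathsf q=O(t^A)$ by (10) and (11).
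- If $|y_i|<\epsilon^2$, Lemma 10(3) puts $\mu_i$ within $t^A\epsilon^2$ of the segment $[-\pi,\pi]\times\{0\}$. It is at least $\epsilon/2$ from the endpoints, so $|\Theta_i|<\pi$. Then $\mathsf q=O(t)$ by (11).

If $|y_i|\ge|x_i|$, argue in the same way with the second line.

**Step 3: the maximum principle.** Fix $l$ and a sign. On $W$ consider
$$\Psi=\pm f_l+\epsilon^{1/2}\sum_{j\le k}\big(|z_j|^2-V_{jj}(z,\Theta)\big).$$
By (10), $V_{jj}=1/(2\varrho_j)+O(\log t)$. On $Z$, (17) gives $\Psi=O(\epsilon^{1/2}\log t)$. Where some $\varrho_j$ equals $\epsilon$, Step 2 gives $\Psi\le t^A-\frac12\epsilon^{-1/2}$, which tends to $-\infty$. So for large $t$, all $\varrho_j$ exceed $\epsilon$ at a maximum point $m$ of $\Psi$.

Suppose $m\notin Z$, and choose $i\le k$ with $|z_i(m)|<\rho$. Then $m$ is a local maximum of $\Psi$ on the submanifold $\{z_j=z_j(m)\text{ for all }j\ne i\}$. By (15), its tangent space contains $\mathcal H$. The second-order Lagrange multiplier condition, together with $\Delta_{\mathcal H}z_j=0$, gives $\Delta_{\mathcal H}\Psi(m)\le0$. But (18) and (19) give
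$$\Delta_{\mathcal H}\Psi(m)\ge t^{-A}\epsilon^{5/2}-O(\epsilon^3)>0.$$
This is a contradiction, so $m\in Z$. It follows that on $W$,
$$|f|=O\Big(\epsilon^{1/2}\Big(\log t+\sum_{j\le k}\varrho_j^{-1}\Big)\Big).$$

In particular, $f=O(\epsilon^{1/4})$ wherever $|z_i|\ge\epsilon^{1/4}$ for all $i\le k$. There $f=Q(z,\theta)-Q(z,\Theta)$, so (13) gives $\Theta-\theta=O(\epsilon^{1/4})$. Both $e^{\mathrm i\Theta_j}$ and $e^{\mathrm i\theta_j}$ are moderate, and Lemma 8 finishes the proof. ∎

**Completion of the proof of Theorem 1.** Write $g_t=g_t^{\rm OV}(\Gamma\cdot,\cdot)$. The endomorphisms $\Gamma^{\pm1}$ are moderate and commute with $I$. By (9) and Propositions 9 and 11, $\iota_{X_j}(\omega_t-\omega_t^{\rm OV})$ is negligible. Hence $(\Gamma-1)X_j$ is negligible.

Let $J'$ be the second complex structure of $g_t^{\rm OV}$. The two metrics have the same form $\omega_J=\operatorname{Re}(2t\Omega)$, so $\Gamma J=J'$. From $J^2=J'^2=-1$ we get $\Gamma J'=J'\Gamma^{-1}$. Therefore
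$$(\Gamma-1)J'X_j=-J'\Gamma^{-1}(\Gamma-1)X_j$$
is also negligible.

Over $U'$, the vectors $X_j,\ IX_j,\ J'X_j,\ IJ'X_j$ form a frame. Its Gram matrix for $g_t^{\rm OV}$ consists of four diagonal blocks equal to $V^{-1}$. Where all $|z_i|\ge e^{-\eta t}$ for $i\le k$, we have $V=O(e^{\eta t})$. So for small $\eta$, we have $\Gamma-1=O(e^{-\eta t})$ on that part of $M_1$. By Lemma 8, $\Gamma-1$ is negligible on $M$.

Finally, $(g_t^{\rm OV})^{\pm1}$ are moderate. Passing from fixed charts to the norms and covariant derivatives of $g_t^{\rm OV}$ thus costs only powers of $t$. Shrinking $U$ gives the theorem in degree zero, and Proposition 6 gives it in all degrees. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* On the Hitchin section $u=0$, so $\theta=0$. Hence (1) restricts to $4t^2\sum V_{ij}(z,0)\,dz_i\,d\bar z_j$. With Theorem 1, this is the stated formula.

At a fixed $z\in U'$, the terms involving $\kappa$ and their derivatives are $O(t^Ae^{-2\ell t})$. Hence so is $g_t^{\rm OV}-g_t^{\rm sf}$ on that fibre. If $2\ell<\delta$, the same upper bound holds for $g_t-g_t^{\rm sf}$. The formula on the section and the asymptotic $K_0(x)\sim\sqrt{\pi/(2x)}\,e^{-x}$ give the matching lower bound. ∎

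*Proof of Corollary 3.* Let $k=1$, and first take $d=0$. Write $z_1=\xi^2$. By (4), the half-period $w=\pi\mathrm i\tau e_1$ extends across $\xi=0$ as the immersion
$$x_1=\xi e^{\pi\mathrm i\tau_{11}^0},\qquad y_1=\xi e^{-\pi\mathrm i\tau_{11}^0},\qquad x_j=e^{\pi\mathrm i\tau_{1j}^0}\quad(j>1),$$
with coordinates $(\xi,z_2,\dots,z_N)$. Its image is open in the Lagrangian fixed locus of the isometry $\sigma$, so it is totally geodesic for $g_t$.

On this submanifold $\theta=-\pi e_1$, and near $\xi=0$ we have $V_{11}=1/(4t|\xi|^2)+\Lambda+O(1)$. The metric induced by (1) therefore has components
$$\mathsf g_{1\bar1}=4t+16t^2|\xi|^2(\Lambda+O(1)),\qquad\mathsf g_{1\bar j}=8t^2\xi\,Y^0_{1j},\qquad\mathsf g_{i\bar j}=4t^2Y^0_{ij}\qquad(i,j>1).$$
The matrix $(Y^0_{ij})_{i,j>1}$ is uniformly positive, since $V\ge c$. At $\xi=0$, the sectional curvature of the $\xi$-line is
$$\frac{2}{\mathsf g_{1\bar1}^2}\Big(-\partial_\xi\partial_{\bar\xi}\mathsf g_{1\bar1}+\sum_{a,b}\mathsf g^{a\bar b}\,\partial_\xi\mathsf g_{1\bar b}\,\partial_{\bar\xi}\mathsf g_{a\bar1}\Big)=-2\Lambda+O(1)=-\frac{\log t}\pi+O(1).$$
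By Theorem 1 the same holds for $g_t$, in every degree.

It remains to find an irreducible spectral curve with exactly one node. Choose $P\in C$ such that $K_C^n(-2P)$ is base-point free. Any $P$ works for degree reasons, unless both $n$ and the genus equal 2. In that case take a Weierstrass point.

Consider the curve $\lambda^n+q_{n-2}\lambda^2+q_n=0$. Here $q_{n-2}\in H^0(K_C^{n-2})$ is nonzero at $P$, and $q_n\in H^0(K_C^n(-2P))$ is general. For $n=2$, omit the middle term. By Bertini's theorem the curve is smooth away from the fibre over $P$. In that fibre its only singularity is a node at $\lambda=0$.

If the curve split into parts of degrees $n_1$ and $n_2$, they would meet with total multiplicity $n_1n_2\deg K_C\ge2$. A single node cannot account for this, so the curve is irreducible.

Finally, $\mathcal M_d$ is locally isometric to the product of a flat factor and the trace-free, fixed-determinant moduli space. The latter therefore also has unbounded curvature. ∎
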